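\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{question}[theorem]{Question}
\newtheorem{questions}[theorem]{Questions}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
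\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Poisson fields of simple algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simple algebraic group and every pair of Belavin--Drinfeld
$r$-matrices, we decide whether the Poisson field of rational functions on
the group is generated by a log-canonical transcendence basis. This happens
exactly when a certain permutation of part of the Dynkin diagram reverses no
component. As a consequence, the Gekhtman--Shapiro--Vainshtein conjecture on
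cluster structures for Poisson--Lie groups is false for $SL_n$, $n\ge8$, and
in type $D_{2k+1}$, $k\ge2$, even if generalized cluster structures are
allowed. For all other simple groups, every Belavin--Drinfeld Poisson--Lie
bracket has log-canonical generators. The obstruction comes from Poisson
valuations.
\end{abstract}

\maketitle

\section*{Introduction}

A Poisson field is hard to recognize from a formula for its bracket, since a
birational change of variables can alter the formula completely. Goodearl and
Zhang \cite{GZ} study this problem in two variables, using the Poisson
valuations of \cite{HTWZ}. One of their basic models is the $q$-skew Poisson
field $\Bbbk(x,y)$ with $\{x,y\}=qxy$. Here we consider its analogs in any
number of variables. The base field $\Bbbk$ is algebraically closed of
characteristic zero.

\begin{definition}\label{def0.1}
Let $K$ be a Poisson field with Poisson center $F$.
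\begin{enumerate}
\item $K$ is \emph{skew} if $K=\Bbbk(x_1,\dots,x_n)$, where the $x_i$ are
algebraically independent and \emph{log-canonical}, that is,
$\{x_i,x_j\}\in\Bbbk x_ix_j$.
\item $K$ has a \emph{polynomial flag over its center} if
$K=F(x_1,\dots,x_n)$, where the $x_i$ are algebraically independent over $F$
and $\{x_i,x_j\}\in F[x_1,\dots,x_n]$.
\end{enumerate}
\end{definition}

The first property implies the second (Lemma \ref{lem7.1}). Goodearl and
Launois \cite{GL} proved that a large class of Poisson polynomial algebras
have skew fraction fields. This is a Poisson form of the quantum
Gel'fand--Kirillov conjecture. The second property is a relative form of the
one in \cite[Question 0.10]{GZ}.

Let $G$ be a connected simple algebraic group. By Belavin and Drinfeld
\cite{BD}, the factorizable Poisson--Lie structures on $G$ are given by a
\emph{triple} and a continuous \emph{Cartan part}. A triple is an isometry
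$\gamma\colon I_1\to I_2$ between sets of simple roots which maps no nonempty
subset onto itself. We write $\fq$ for a triple together with a Cartan part.
Two such data $\fq$, $\fq'$, one acting on the left and one on the right,
define a Poisson bracket on $G$ (see \S\ref{sec1.1}). It is a Poisson--Lie
bracket when $\fq=\fq'$. We denote the Poisson field $\Bbbk(G)$ by
$K\{\fq,\fq'\}$.

\begin{question}[Gel'fand--Kirillov Problem]\label{que0.2}
When is $K\{\fq,\fq'\}$ skew?
\end{question}

\begin{question}[Polynomial Flag Problem]\label{que0.3}
When does $K\{\fq,\fq'\}$ have a polynomial flag over its center?
\end{question}

The expected answer has been ``always'', because of the following conjecture.

\begin{conjecture}[Gekhtman--Shapiro--Vainshtein \cite{GSV1}]\label{con0.4}
For every simple complex group $G$ and every triple, the coordinate ring of
$G$ is the upper cluster algebra of a cluster structure which is compatible
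with the Poisson--Lie brackets attached to the triple.
\end{conjecture}

Compatibility means that each extended cluster is log-canonical, so the
conjecture implies that $K\{\fq,\fq\}$ is skew. It was verified for $SL_n$,
$n\le4$, in \cite{GSV1}, for $SL_5$ by Eisner \cite{Ei}, and for the oriented
aperiodic triples of $SL_n$ in \cite{GSV2}. An example in $GL_6$ which is not
aperiodic leads to a \emph{generalized} cluster structure \cite{GSV3}, and
the conjecture is now usually stated so as to allow these. The weaker
statement still implies that $K\{\fq,\fq\}$ is skew. In \cite{GSV4}, a
rational Poisson map from the standard bracket to a Belavin--Drinfeld bracket
is constructed for every simply connected $G$, and it is shown to be
birational for aperiodic data in type $A$. See also the recent work
\cite{LV} on Belavin--Drinfeld bivectors.

We answer both questions in all cases. Let $\alpha^*=-w_0\alpha$ be the
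opposition involution of the Dynkin diagram.

\begin{definition}\label{def0.5}
Let $\gamma\colon I_1\to I_2$ and $\gamma'\colon I_1'\to I_2'$ be the triples
of $\fq$ and $\fq'$. Define a partial map on simple roots by
$$\theta(\alpha):=\bigl(\gamma'^{-1}(\gamma(\alpha)^*)\bigr)^* .$$
Let $I_\infty$ be the set of roots on which all powers of $\theta$ are
defined, so that $\theta$ is an isometry of $I_\infty$. The pair $(\fq,\fq')$
is \emph{twisted} if some power of $\theta$ maps a connected component of
$I_\infty$ to itself by a map other than the identity. Otherwise it is
\emph{untwisted}.
\end{definition}

\begin{theorem}\label{thm0.6}
For every $G$ and all $\fq$, $\fq'$, the following are equivalent.
\begin{enumerate}
\item $K\{\fq,\fq'\}$ is skew.
\item $K\{\fq,\fq'\}$ has a polynomial flag over its center.
\item The pair $(\fq,\fq')$ is untwisted.
\end{enumerate}
\end{theorem}

In particular, the answer depends neither on the Cartan parts nor on the
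isogeny type of $G$.

\begin{corollary}\label{cor0.7}
\begin{enumerate}
\item If $G$ has type $A_n$ with $n\ge7$, or type $D_{2k+1}$ with $k\ge2$,
then there is a triple for which no $K\{\fq,\fq\}$ is skew. Hence Conjecture
\ref{con0.4} is false for $G$, also for generalized cluster structures.
\item For every other simple group $G$, all the Poisson fields
$K\{\fq,\fq\}$ are skew.
\end{enumerate}
\end{corollary}

For instance, the conjecture fails for $SL_8$ and the triple
$$\alpha_1\mapsto\alpha_5,\qquad\alpha_2\mapsto\alpha_6,\qquad
\alpha_6\mapsto\alpha_3,\qquad\alpha_7\mapsto\alpha_2 .$$
In the untwisted case we construct log-canonical generators only, and not a
cluster structure. The aperiodic case of \cite{GSV2,GSV4} is the case
$I_\infty=\emptyset$, for which we claim no novelty.

Here is the idea of the proof. The symplectic leaves of $G$ are governed by
twisted conjugacy classes in a Levi subgroup, as was shown by Yakimov
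\cite{Ya} and by Lu and Yakimov \cite{LY}. In the untwisted case these are
conjugacy classes of matrices, and we adapt the cyclic vector argument that
Gel'fand and Kirillov used for $\sll_n$ \cite{GK}. In the twisted case one of
them is a congruence class of bilinear forms. The form defines a quaternion
algebra which does not come from the center, but which is unramified at every
valuation ring closed under the bracket. This is a Poisson version of the
Artin--Mumford method \cite{AM}. The idea of looking for an obstruction over
the center comes from \cite{CTKPR,Pr}, where it is applied to ordinary
rationality.

The paper is organized as follows. Section 1 reduces the problem to the case
$I_1=I_\infty$, and Section 2 attaches a monodromy operator to that case.
Section 3 proves the main result on valuations. Twisted and untwisted pairs
are treated in Sections 4 and 5. Section 6 specializes to Poisson--Lie groups,
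and Section 7 is an appendix of standard facts.

\subsection{Conventions}
Fix opposite Borel subgroups $B^\pm=HN^\pm$ of $G$ and Chevalley generators
of $\fg$. Lie algebras are denoted by German letters, and $(-,-)$ is the
Killing form of $\fg$. For a set $I$ of simple roots, $P_I^\pm=L_IU_I^\pm$
are the standard parabolic subgroups, $N_I^\pm:=N^\pm\cap L_I$, and $\fs_I$ is
the derived algebra of the Lie algebra of $L_I$. The longest element of the
Weyl group of $I$ is $w_I$. Weyl group elements are identified with fixed
representatives in $G$, and $|w|$ is the length of $w$. For $p\in P_I^\pm$ we
write $\bar p$ for the induced inner automorphism of $\fs_I$.

A Poisson bracket gives an alternating form $\pi$ on differentials, with
$\pi(da,db)=\{a,b\}$. We write $\pi^\sharp\alpha$ for the vector field
$\pi(\alpha,-)$.

\section{Some initial results}\label{sec1}

We recall the brackets, and then show that roots outside $I_\infty$ can be
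deleted without changing the Poisson field.

\subsection{The brackets}\label{sec1.1}
Give $\fd:=\fg\oplus\fg$ the form
$\langle(x_1,x_2),(y_1,y_2)\rangle:=(x_1,y_1)-(x_2,y_2)$. We identify $G$ with
the diagonal of $G\times G$, and denote its Lie algebra in $\fd$ by
$\fg_\Delta$. A triple $\gamma$ extends to an isometric isomorphism
$\fs_{I_1}\to\fs_{I_2}$. Set
$$\fq_\gamma:=(\fu^+_{I_1}\oplus\fu^-_{I_2})+\{(x,\gamma x)\mid x\in\fs_{I_1}\},$$
and let $Q_\gamma\subset G\times G$ be the connected subgroup with this Lie
algebra. A \emph{Cartan part} is a Lagrangian subspace
$\fc\subset\fh\oplus\fh$ which is complementary to the diagonal and contains
$(\alpha^\vee,\gamma(\alpha)^\vee)$ for all $\alpha\in I_1$. Then
$$\fq:=\fq_\gamma+\fc$$
is a Lagrangian subalgebra with $\fd=\fg_\Delta\oplus\fq$. The corresponding
$r$-matrix is the operator $R$ on $\fg$ such that $(Rx,Rx-x)\in\fq$ for all
$x$. Given $\fq$ and $\fq'$, let $G_{\fq,\fq'}$ be $G$ with the bracket
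\begin{equation}\label{E1.0.1}\tag{E1.0.1}
\{\phi,\psi\}=(R\nabla\phi,\nabla\psi)-(R'\nabla'\phi,\nabla'\psi),
\end{equation}
where $\nabla$ and $\nabla'=\Ad_g^{-1}\nabla$ are the gradients for left and
right translations. Let $\rho:=dg\,g^{-1}$, viewed as a form with values in
$\fg_\Delta$.

\begin{lemma}\label{lem1.1}
\begin{enumerate}
\item At $g\in G_{\fq,\fq'}$ we have $v=\pi^\sharp\alpha$ if and only if there
are $a\in\fq$ and $a'\in\fq'$ with $\rho(v)=a-\Ad_ga'$ and
$\alpha=\langle a,\rho\rangle$.
\item Multiplication $G_{\fq,\fq''}\times G_{\fq'',\fq'}\to G_{\fq,\fq'}$ is
Poisson.
\item Inversion is an anti-Poisson map which interchanges $\fq$ and $\fq'$.
The Chevalley involution is an anti-Poisson map which replaces
$\gamma,\gamma'$ by $\gamma^{-1},\gamma'^{-1}$.
\item Let $M\subseteq G$ be a closed connected subgroup whose annihilator in
$\fq$ is a subalgebra. Then the left $M$-invariant rational functions on
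$G_{\fq,\fq'}$ are closed under the bracket.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\alpha$ has gradients $x$ and $x'$, then $a=(Rx,Rx-x)$ and
$a'=(R'x',R'x'-x')$ satisfy the conditions with $v=\pi^\sharp\alpha$.
Conversely, $\alpha$ determines $a$, and $a$ determines $a'$ because
$\fd=\fg_\Delta\oplus\Ad_g\fq'$.

(2)(3) These are immediate from \eqref{E1.0.1}.

(4) This is Poisson reduction by a coisotropic subgroup of the Poisson--Lie
group $G_{\fq,\fq}$; see \cite{STS}.
\end{proof}

Every component of $I_1$ has type $A$. Indeed, any other component would
contain the unique branch node or multiple bond of the diagram, and $\gamma$
would fix a root.

Let $\gamma_+\colon N^+\to N^+$ be the projection onto $N^+_{I_1}$ followed by
$\gamma$. Then $(n,\gamma_+n)\in Q_\gamma$ for all $n\in N^+$, and a power of
$\gamma_+$ is trivial. For $u\in N^+$ put
$$\widehat u:=\cdots\gamma_+^3(u)\gamma_+^2(u)\gamma_+(u)\in N^+_{I_2},
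\qquad\text{so that}\qquad \widehat u=\gamma_+(\widehat u\,u).$$
The map $n\mapsto\gamma_+(n)^{-1}n$ is an automorphism of the variety $N^+$,
with inverse $u\mapsto\widehat u\,u$. Consequently $u\mapsto\widehat u$ is an
isomorphism of varieties $N^+_{I_1}\to N^+_{I_2}$.

\subsection{Deleting roots}
The change of variables in the next lemma is of the kind introduced in
\cite{GSV4}. The proof is modelled on the gauge transformations of Dirac
structures in \cite{ABM}.

\begin{lemma}\label{lem1.2}
Let $\widetilde\fq$ have the same Cartan part as $\fq$, and let its triple be
the restriction of $\gamma$ to $I:=I_1\cap(I_1')^*$. Then
$K\{\fq,\fq'\}\cong K\{\widetilde\fq,\fq'\}$.
\end{lemma}

\begin{proof}
Write a point of the open Bruhat cell as $g=nb$, with $n\in N^+$ and
$b\in w_0B^+$. Set
$$q:=(n,\gamma_+n),\qquad u:=\gamma_+(n)^{-1}n,\qquad
\sigma:=q^{-1}(g,g)=(b,ub).$$
Then $g\mapsto\sigma$ identifies the cell with the variety
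$\mathcal S:=\{(b,ub)\mid b\in w_0B^+,\ u\in N^+\}$, which does not depend on
$\gamma$. We show that the two brackets agree on $\mathcal S$.

Let $\vartheta:=q^{-1}dq$, $\varsigma:=d\sigma\,\sigma^{-1}$ and
$\beta:=db\,b^{-1}$. Then $\rho=\Ad_q(\vartheta+\varsigma)$, and $\vartheta$
takes values in $\fq$. In Lemma \ref{lem1.1}(1) we also have
$\alpha=\langle\Ad_ga',\rho\rangle$. So $v=\pi^\sharp\alpha$ if and only if
there is $c\in\Ad_\sigma\fq'$ with $\varsigma(v)+c\in\fq$ and
$\alpha=\langle c,\vartheta+\varsigma\rangle$. As $\fq$ is isotropic,
$\langle c,\vartheta\rangle=-\langle\varsigma(v),\vartheta\rangle$. With
$\mu:=\gamma_+(n^{-1}dn)$ we have
$$\varsigma=(\beta,\ du\,u^{-1}+\Ad_u\beta),\qquad
\vartheta=(u^{-1}du+\Ad_u^{-1}\mu,\ \mu).$$
Since $\fn^+$ is isotropic,
$\langle\varsigma(v),\vartheta\rangle=(\beta(v),u^{-1}du)$. Thus
$v=\pi^\sharp\alpha$ if and only if, for some $c\in\Ad_\sigma\fq'$,
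\begin{equation}\label{E1.2.1}\tag{E1.2.1}
\varsigma(v)+c\in\fq\qquad\text{and}\qquad
\alpha=\langle c,\varsigma\rangle-(\beta(v),u^{-1}du).
\end{equation}

Suppose this holds, and write
$$\varsigma(v)+c=(x+y_1,\ \gamma x+y_2)+h,\qquad
x\in\fs_{I_1},\ y_1\in\fu^+_{I_1},\ y_2\in\fu^-_{I_2},\ h\in\fc.$$
The form $\beta$ takes values in $\fb^-$, and
$\Ad_b\fp^+_{I_1'}=\fp^-_{(I_1')^*}$. Hence $x\in\fp^-_{(I_1')^*}$, and
$x=x_0+z$ with $x_0\in\fs_I+\fh$ and $z\in\fs_{I_1}\cap\fu^-_{(I_1')^*}$. Put
$\tilde c:=c-(z,0)$. Then $\tilde c\in\Ad_\sigma\fq'$, because
$\Ad_b\fu^+_{I_1'}=\fu^-_{(I_1')^*}$. Next,
$\varsigma(v)+\tilde c\in\widetilde\fq$, because
$\gamma z\in\fu^-_{\gamma I}$. Finally
$\langle\tilde c,\varsigma\rangle=\langle c,\varsigma\rangle$, because
$(z,\fb^-)=0$. So \eqref{E1.2.1} holds for $\widetilde\fq$ with the same $v$
and $\alpha$.
\end{proof}

Call a pair \emph{periodic} if $I_1'=I_1^*$ and $I_2'=I_2^*$. In that case
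$I_\infty=I_1$.

\begin{corollary}\label{cor1.3}
Every $K\{\fq,\fq'\}$ is isomorphic to the Poisson field of a periodic pair
with the same $I_\infty$ and the same $\theta|_{I_\infty}$.
\end{corollary}

\begin{proof}
By Lemmas \ref{lem1.2} and \ref{lem1.1}(3), we may delete from $I_1$ the roots
$\alpha$ with $\alpha^*\notin I_1'$, or those with
$\gamma(\alpha)^*\notin I_2'$. The same holds with the two triples
interchanged. No such step removes a root of $I_\infty$ from $I_1$, or a root
of $I_\infty^*$ from $I_1'$. When no step is possible, the pair is periodic.
\end{proof}

\section{The monodromy}\label{sec2}

In this section the pair is periodic. Set $K:=K\{\fq,\fq'\}$ and
$\fs:=\fs_{I_1}$. The set
$$D^\circ:=P^+_{I_1}w_0P^+_{I_1'}\times P^-_{I_2}w_0P^-_{I_2'}$$
is open in $G\times G$. Each of its points lies in
$U^+_{I_1}l_1w_0U^+_{I_1'}\times U^-_{I_2}l_2w_0U^-_{I_2'}$ for unique
$l_i\in L_{I_i}$. Define the \emph{monodromy}
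$$A:=\Ad(l_1w_0)\circ\gamma'^{-1}\circ\Ad(l_2w_0)^{-1}\circ\gamma\ \in\Aut(\fs).$$
It lies in the component $\cA$ of $\Aut(\fs)$ determined by the diagram
automorphism $\theta$. Let $G^\circ:=G\cap D^\circ$. If $J$ is a component of
$I_1$ and $k\ge1$ is minimal with $\theta^kJ=J$, we set
$A_J:=A^k|_{\fs_J}$. This lies in a component $\cA_J$ of $\Aut(\fs_J)$. It is
an inner automorphism if and only if $\theta^k$ is trivial on $J$.

\begin{lemma}\label{lem2.1}
\begin{enumerate}
\item Left multiplication by $(p_1,p_2)\in P^+_{I_1}\times P^-_{I_2}$ replaces
$A$ by $\bar p_1A(\gamma^{-1}\bar p_2\gamma)^{-1}$. In particular, left
translations by $\fq$ conjugate $A$. Right translations by $\fq'$ fix $A$.
\item The morphisms $A\colon G^\circ\to\cA$ and $A_J\colon G^\circ\to\cA_J$ are
smooth.
\item For $u\in N^+_{I_1}$ and $g\in G^\circ$, we have
$\widehat ug\in G^\circ$, and $A(\widehat ug)$ is the conjugate of
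$A(g)\bar u^{-1}$ by $\widehat u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This follows from the definition of $A$. For the Cartan part, note that
$(h_1,h_2)\in\fc$ is orthogonal to $(\alpha^\vee,\gamma(\alpha)^\vee)$, so
$\alpha(h_1)=\gamma(\alpha)(h_2)$ for $\alpha\in I_1$.

(2) By (1), $A$ is smooth on $D^\circ$. Its differential kills $\Ad_g\fq'$,
which is complementary to $\fg_\Delta$. The map $\cA\to\cA_J$ is smooth.

(3) Apply (1) with $p_1=p_2=\widehat u=\gamma_+(\widehat u\,u)$.
\end{proof}

We identify $\fs$ with $\ad\fs$. Then $dA\,A^{-1}$ is a form with values in
$\fs$.

\begin{lemma}\label{lem2.2}
There is an operator $\sR\in\End_\Bbbk(\fs_J)$ with the following property.
For $\eta\in\fs_J\otimes K$, put $\eta^\flat:=(\eta,dA_J\,A_J^{-1})$ and
$\zeta:=(1-A_J^{-1})\eta$. Then
\begin{equation}\label{E2.2.1}\tag{E2.2.1}
(\pi^\sharp\eta^\flat)(A_J)=[\ad(\eta+\sR\zeta),A_J].
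\end{equation}
\end{lemma}

\begin{proof}
We have $\eta^\flat=(\tilde\eta,dA\,A^{-1})$ with
$\tilde\eta:=\sum_{i=0}^{k-1}A^{-i}\eta$. The component of $\tilde\eta$ in
$\fs_J$ is $\eta$, and $(1-A^{-1})\tilde\eta=\zeta$. Regard $\eta^\flat$ as a
covector on $D^\circ$ at $g$, and let $\xi\in\fd$ be its gradient for left
translations with respect to $\langle-,-\rangle$. By Lemma \ref{lem2.1}(1),
$\xi\in(\Ad_g\fq')^\perp=\Ad_g\fq'$ and
$$\xi\equiv(\tilde\eta,\gamma A^{-1}\tilde\eta)
=(\tilde\eta,\gamma\tilde\eta)-(0,\gamma\zeta)
\pmod{\fu^+_{I_1}\oplus\fu^-_{I_2}}.$$
Let $p\colon\fd\to\fq$ be the projection along $\fg_\Delta$. By Lemma
\ref{lem1.1}(1), $\pi^\sharp\eta^\flat$ is left translation by $p\xi-\xi$. The
term $\xi$ does not move $A$, and
$p\xi\equiv(\tilde\eta,\gamma\tilde\eta)-p(0,\gamma\zeta)$ conjugates it. So
we may take $-\sR\zeta$ to be the $\fs_J$-component of the first entry of
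$p(0,\gamma\zeta)$.
\end{proof}

\begin{lemma}\label{lem2.3}
Let $F$ be the Poisson center of $K$.
\begin{enumerate}
\item Every rational function of $A$ which is invariant under conjugation by
inner automorphisms belongs to $F$.
\item $F$ is algebraic over the field generated by these functions and by the
values of the characters of $L_{I_1}\times L_{I_2}$ at $(l_1,l_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The gradient $\xi$ of such a function lies in $\Ad_g\fq'$ and in
$\fq^\perp=\fq$. Hence $p\xi-\xi=0$.

(2) Let $v$ be a tangent vector at a general point $g$ which kills all the
listed functions. By Lemma \ref{lem2.1}(2) and Rosenlicht's theorem, $dA(v)$
is tangent to the conjugacy class of $A$. Subtracting a left translation from
$\fq_\gamma$, we get a tangent vector to $D^\circ$ which kills $A$ and the
characters. Such a vector moves $(l_1,l_2)$ as a right translation by some
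$(x,\gamma'x)$ does, so it lies in
$(\fu^+_{I_1}\oplus\fu^-_{I_2})+\Ad_g\fq_{\gamma'}$. Hence
$\rho(v)\in\fq+\Ad_g\fq'$. By Lemma \ref{lem1.1}(1), $v$ is in the image of
$\pi^\sharp$, and so it kills $F$. In characteristic zero this implies the
assertion.
\end{proof}

\section{Valuations and bilinear forms}\label{sec3}

This section does not involve $G$. Fix $m\ge3$ and put
$\ell:=\lfloor m/2\rfloor$. Let $E:=\Bbbk(\lambda_1,\dots,\lambda_\ell)$ be a
rational function field. Let $\iota$ be the involution which inverts all the
$\lambda_i$, and let $E_0$ be its fixed field. Put
$\lambda_{-i}:=\lambda_i^{-1}$ and $\lambda_0:=1$. The index $0$ is used only
when $m$ is odd.

Let $K$ be a Poisson field which is finitely generated over a central
subfield $F\supseteq E_0$. Assume that $KE:=K\otimes_{E_0}E$ is a field. A
\emph{norm} means a norm from $(KE)^\times$. Let $\sB\in GL_m(K)$, viewed as a
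bilinear form on $V:=K^m$. Set $\fs:=\sll_m(K)$, with a nonzero constant
multiple $(-,-)$ of the trace form, and
$$A(x):=-\sB^{-1}x^T\sB,\qquad\Sigma:=\sB^{-1}\sB^T,
\qquad\text{so that}\qquad A^2=\Ad\Sigma .$$
We assume that
\begin{enumerate}
\item[(a)] the eigenvalues of $\Sigma$ are the $\lambda_i$, and
\item[(b)] $A$ satisfies \eqref{E2.2.1} for some $\sR\in\End_\Bbbk(\sll_m)$.
\end{enumerate}

We have $\sB(x,\Sigma y)=\sB(y,x)$, so $\Sigma$ is an isometry. Hence $V$ is
the orthogonal sum of the spaces
$V_i:=\ker(\Sigma+\Sigma^{-1}-s_i)$, $i\ge0$, where
$s_i:=\lambda_i+\lambda_i^{-1}$. Choose $0\ne e\in V_i$ and put
$$h_i:=\sB(e,e).$$
For $i>0$, the vectors $e$, $\Sigma e$ form a basis of $V_i$ with Gram matrix
\begin{equation}\label{E3.0.1}\tag{E3.0.1}
h_i\begin{pmatrix}1&1\\ s_i-1&1\end{pmatrix}.
\end{equation}
The associated quadratic form is $h_i(x+\lambda_iy)(x+\lambda_i^{-1}y)$. So
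each $h_i$ is nonzero and well defined up to norms. The classes of the
products $h_ih_j$ modulo norms do not change if $\sB$ is multiplied by a
scalar or replaced by a congruent form. These classes define the quaternion
algebras mentioned in the introduction.

The valuations in the next theorem are special $1$-valuations in the sense of
\cite{HTWZ}.

\begin{theorem}\label{thm3.1}
Let $O$ be a discrete valuation ring of $K$, essentially of finite type over
$F$, such that $\{O,O\}\subseteq O$. Let $\nu$ be its valuation and $\kappa$
its residue field, and assume that $\kappa\otimes_{E_0}E$ is a field. Then the
integers $\nu(h_i)$ all have the same parity.
\end{theorem}

\begin{proof}
Let $\eps$ be a uniformizer. After rescaling the vectors $e$, we may assume
that $\nu(h_i)\in\{0,1\}$.

\textbf{Step 1: Two integral structures.}
Let $(f_j)$ be the basis of $V$ formed by the vectors $e$ and $\Sigma e$
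above. Give those in $V_i$ the weight $\nu(h_i)/2$, and put
$w(\sum c_jf_j):=\min(\nu(c_j)+w(f_j))$. For $r\in\frac12\ZZ$, let
$$\gl_r:=\{x\in\End V\mid w(xv)\ge w(v)+r\ \text{ for all }v\},\qquad
\fs_r:=\fs\cap\gl_r .$$
By \eqref{E3.0.1}, $w$ is self-dual for $\sB$, so $A$ preserves each $\fs_r$.
Note that $\tr\gl_{-1/2}\subseteq O$ and $\tr\gl_{1/2}\subseteq\eps O$. The
lattices $\fs_0$ and $\fs_{-1/2}$ are dual to each other, and
$\Lambda:=\sll_m(O)$ is self-dual.

Let $\sV:=\fs_{-1/2}/\fs_0$. The form $\eps(-,-)$ induces a nondegenerate form
on this $\kappa$-space. Let $\bar V_{\rm ev}:=V_{w\ge0}/V_{w>0}$ and
$\bar V_{\rm od}:=V_{w\ge1/2}/V_{w>1/2}$. Then
\begin{equation}\label{E3.1.1}\tag{E3.1.1}
\sV=\Hom(\bar V_{\rm ev},\bar V_{\rm od})\oplus\Hom(\bar V_{\rm od},\bar V_{\rm ev}).
\end{equation}
We must show that $\sV=0$.

Let $\sU\subseteq\sV$ be the image of $\Lambda\cap\fs_{-1/2}$. By Lemma
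\ref{lem7.2}, $O^m$ has a basis $(b_j)$ which splits $w$. Then $\sV$ has a
basis of rescaled matrix units $b_j\mapsto b_{j'}$, indexed by the pairs with
$w(b_j)-w(b_{j'})\notin\ZZ$. The subspace $\sU$ is spanned by those with
$w(b_j)>w(b_{j'})$. Therefore $\sU=\sU^\perp$, and $\sU$ is the sum of its
intersections with the two summands in \eqref{E3.1.1}.

\textbf{Step 2: Logarithmic forms.}
Let $\Omega_{\log}\subset\Omega_{K/F}$ be the $O$-module generated by the
forms $da/a$, $a\in K^\times$. It is a lattice. Its dual consists of the
$F$-derivations $D$ with $\nu(Da)\ge\nu(a)$ for all $a$. Call $\eta\in\fs$
\emph{admissible} if $\zeta=(1-A^{-1})\eta$ lies in $\Lambda\cap\fs_{-1/2}$.
We claim that then $\eta^\flat\in\Omega_{\log}$.

Take $D$ in the dual lattice. Let $D$, $D_b$, $D_f$ act on $V$ by
differentiating coordinates in the standard basis, in $(b_j)$, and in $(f_j)$,
respectively. The first two preserve $O^m$, and the last two do not decrease
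$w$. Hence the $K$-linear operator $D-D_f$ lies in $\gl_m(O)+\gl_0$. By
\eqref{E3.0.1}, $D_f$ changes $\sB$ by an infinitesimal congruence which is
the scalar $Dh_i/2h_i\in O$ on $V_i$. It follows that
$D(A)=[\ad\vartheta,A]$ for some $\vartheta\in\Lambda+\fs_0$. Thus
$$\eta^\flat(D)=(\eta,(1-A)\vartheta)=(\zeta,\vartheta)\in O,$$
which proves the claim.

\textbf{Step 3: $\sU$ is stable under $A$.}
This is clear if $A\Lambda\subseteq\Lambda$. Otherwise, let $f$ be an entry of
least valuation in the matrix of $A$ for a basis of $\sll_m(\Bbbk)$. Then
$\nu(f)<0$. For $a\in K^\times$ the element $a^{\nu(f)}f^{-\nu(a)}$ is a unit,
and so
$$\Omega_{\log}=O\,dO+O\,df/f .$$
Let $\eta$, $\eta'$ be admissible. Since $[\ad\eta,A]=-A\ad\zeta$, equation
\eqref{E2.2.1} gives
$$(\pi^\sharp\eta^\flat)(A)=-A\ad\zeta+[\ad\sR\zeta,A].$$
As $\zeta$ and $\sR\zeta$ lie in $\Lambda$, we obtain
$\pi(\eta^\flat,df/f)\in O$. The same holds for $\eta'$. By Step 2 we can
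write $\eta^\flat=\omega+c\,df/f$ and $\eta'^\flat=\omega'+c'df/f$, with
$\omega,\omega'\in O\,dO$ and $c,c'\in O$. Then
$$\pi(\eta^\flat,\eta'^\flat)=\pi(\omega,\omega')
+c\,\pi(df/f,\eta'^\flat)+c'\pi(\eta^\flat,df/f)\in O,$$
because $\{O,O\}\subseteq O$. On the other hand, \eqref{E2.2.1} gives
$\pi(\eta^\flat,\eta'^\flat)=(\zeta',\eta+\sR\zeta)$. Hence
\begin{equation}\label{E3.1.2}\tag{E3.1.2}
(\zeta',\eta)\in O\qquad\text{for all admissible }\eta,\eta'.
\end{equation}

Let $\ft$ be the centralizer of $\Sigma$ in $\fs$. The projection onto $\ft$
along $\ft^\perp$, and the inverse of $1-A^{-1}$ on $\ft^\perp$, are
polynomials in $A$ with coefficients in $E_0$. So they preserve the $\fs_r$.
Moreover, $\ft\cap\fs_{-1/2}=\ft\cap\fs_0$ is the self-dual lattice $\ft_O$ of
traceless elements of $O[\Sigma]$.

We claim that the projection $\Lambda\cap\fs_0\to\ft_O$ is onto. If not, some
$t\in\ft_O\setminus\eps\ft_O$ satisfies $(t,\Lambda\cap\fs_0)\subseteq\eps O$.
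By duality, $t\in\eps\Lambda+\fs_{1/2}$, so $t$ is congruent modulo
$\fs_{1/2}$ to an element of $\eps\Lambda$. Then $\tr t^j\in\eps O$ for all
$j\ge1$. This is impossible, since $t$ has an eigenvalue which is a unit.

It follows that each element of $\sU$ is represented by some
$\zeta\in\Lambda\cap\fs_{-1/2}\cap\ft^\perp$. The element
$\eta:=(1-A^{-1})^{-1}\zeta$ is admissible and lies in $\fs_{-1/2}$. By
\eqref{E3.1.2}, its class lies in $\sU^\perp=\sU$. So $\sU$ is stable under
$(1-A^{-1})^{-1}$, and hence under $A$.

\textbf{Step 4: Conclusion.}
Extend scalars from $\kappa$ to the field $\kappa\otimes_{E_0}E$. Then
$\bar V_{\rm ev}\oplus\bar V_{\rm od}$ is the sum of the eigenlines
$\mathsf L_i$ of $\Sigma$, with eigenvalues $\lambda_i$. The space $\sV$ is
the sum of the lines $[i,j]:=\Hom(\mathsf L_j,\mathsf L_i)$ for which
$\nu(h_{|i|})\ne\nu(h_{|j|})$. On each summand of \eqref{E3.1.1}, the
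eigenvalues $\lambda_i/\lambda_j$ of $A^2$ are distinct. By Steps 1 and 3,
$\sU$ is therefore a sum of lines $[i,j]$.

Suppose that $[i,j]\subseteq\sU$. Applying $\iota$ gives
$[-i,-j]\subseteq\sU$, and then applying $A$ gives $[j,i]\subseteq\sU$. But
$[i,j]$ and $[j,i]$ are not orthogonal, while $\sU$ is isotropic. So $\sU=0$,
and $\sV=\sU^\perp=0$.
\end{proof}

\begin{corollary}\label{cor3.2}
Suppose that $K=F(x_1,\dots,x_n)$, where the $x_i$ are algebraically
independent over $F$ and $F[x_1,\dots,x_n]$ is closed under the bracket. Then
each $h_ih_j$ is the product of a norm and an element of $F^\times$.
\end{corollary}

\begin{proof}
Let $P\in F[x_1,\dots,x_n]$ be irreducible. If $P$ factors over $FE$, it is a
norm up to a constant. If not, Theorem \ref{thm3.1} applies to the
localization at $P$. Then $P$ occurs in $h_ih_j$ with even exponent, and $P^2$
is a norm.
\end{proof}

\section{Twisted pairs}\label{sec4}

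\begin{theorem}[Polynomial Flag Problem]\label{thm4.1}
If $(\fq,\fq')$ is twisted, then $K:=K\{\fq,\fq'\}$ has no polynomial flag
over its center $F$.
\end{theorem}

By Corollary \ref{cor1.3} we may assume that the pair is periodic. Choose a
component $J$ for which $A_J$ is outer. Identify $\fs_J$ with $\sll_m$, where
$m\ge3$, so that $N^+_J$ is upper triangular. Then
$A_J(x)=-\sB^{-1}x^T\sB$ for a matrix $\sB$ which is unique up to a scalar,
and this identifies $\cA_J$ with $PGL_m$. Conjugating $A_J$ by $\Ad z$
replaces $\sB$ by $z^{-T}\sB z^{-1}$. Replacing $A_J$ by $A_J\bar u^{-1}$
replaces $\sB$ by $u^{-T}\sB$.

Let $\Bbbk(\chi)\subseteq F$ be the field generated by the coefficients of the
characteristic polynomial of $\Sigma=\sB^{-1}\sB^T$. For generic $\sB$, the
eigenvalues of $\Sigma$ are $\ell=\lfloor m/2\rfloor$ independent quantities,
their inverses, and $1$ if $m$ is odd. The fixed algebra of $A_J$ then has
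dimension $\ell$. So the invariants of the restriction of $A$ to
$\bigoplus_i\fs_{\theta^iJ}$ are algebraic over $\Bbbk(\chi)$. Let $F_0$ be
generated by the characters in Lemma \ref{lem2.3}(2) and by the invariants of
$A$ on the other $\theta$-orbits of components. That lemma shows that
\begin{equation}\label{E4.1.1}\tag{E4.1.1}
F\ \text{ is algebraic over }\ F_0(\chi).
\end{equation}

\begin{lemma}\label{lem4.2}
There is a prime divisor $X\subset G^\circ$ whose valuation is trivial on
$F_0$, and such that, for a representative $\sB$ which is regular and
invertible along $X$, the entry $\sB_{11}$ has a simple zero along $X$ and the
other leading principal minors of $\sB$ are units.
\end{lemma}

\begin{proof}
Let $\gamma_-$ be the projection $\fn^-\to\fn^-_{I_2}$ followed by
$\gamma^{-1}$. Let $e\in\sll_m$ be the matrix unit in position $(2,1)$, and
put $y:=\sum_{i\ge0}\gamma_-^ie\in\fn^-_{I_1}$. Left translation by $\exp(ty)$
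preserves $G^\circ$. Since $\gamma_-y=y-e$, Lemma \ref{lem2.1}(1) shows that
the corresponding vector field $\delta$ satisfies
$\delta A=[\ad y,A]+A\ad e$. So $\delta$ kills $F_0$, and it induces the
vector field
$$\delta\sB=(e-y_J)^T\sB-\sB y_J$$
on $\cA_J$, where $y_J$ is the component of $y$ in $\fs_J$. Both $e-y_J$ and
$y_J$ are strictly lower triangular, and their first columns are not both
zero. Hence $\delta\sB_{11}$ is a nonzero linear form in the entries
$\sB_{j1}$, $\sB_{1j}$ with $j>1$.

On a general orbit of $\exp(ty)$, the entry $\sB_{11}$ is thus a nonconstant
polynomial in $t$, and so it has a zero. Let $X$ be a component of the
preimage in $G^\circ$ of the hyperplane $\sB_{11}=0$. By Lemma
\ref{lem2.1}(2), this preimage is reduced and $X$ dominates the hyperplane.
This gives the assertion about minors, and shows that $\delta$ is not tangent
to $X$. A function killed by $\delta$ therefore has no zero or pole along $X$.
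\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4.1}]
We construct a valuation which contradicts Corollary \ref{cor3.2}. Let
$\Omega$ be an algebraic closure of $\Bbbk(X)$. Completion along $X$ gives a
point $g\in G^\circ(\Omega((\eps)))$ which is generic over $\Bbbk$. By Lemma
\ref{lem4.2}, $\sB(g)$ is the product of a lower unitriangular matrix, a
diagonal matrix with valuations $(1,-1,0,\dots,0)$, and an upper unitriangular
matrix.

For $u\in N_J^+$, Lemma \ref{lem2.1}(3) shows that $\sB(\widehat ug)$ is
congruent to $u^{-T}\sB(g)$ up to a scalar, while the elements of $F_0$ take
the same values at $\widehat ug$ as at $g$. All units of $\Omega[[\eps]]$ are
squares. So one fixed congruence over $\Omega((\eps))$ identifies the family
of matrices $u^{-T}\sB(g)$ with the family of all lower triangular matrices
with diagonal
$$t=(t_1,\dots,t_m):=(\eps,\eps,1,\dots,1).$$

Adjoin to $\Omega$ indeterminates $\mu_1,\dots,\mu_\ell$, and indeterminates
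$a_{ij}$ for the pairs $i>j$ not of the form $(2p,2p-1)$. Call the resulting
field $\Omega'$. Let $\iota$ be the involution which inverts the $\mu_p$ and
fixes $\Omega$ and the $a_{ij}$. Put $\cK:=(\Omega')^\iota((\eps))$, with
valuation $\nu$. Choose $u\in N_J^+(\cK)$ corresponding to the lower
triangular matrix $\sB$ with diagonal $t$ and
$$\sB_{2p,2p-1}=t_{2p}(\mu_p+\mu_p^{-1}),\qquad
\sB_{ij}=\eps^2a_{ij}\ \text{ for the other pairs }i>j.$$
These entries are algebraically independent over $\Omega((\eps))$. So
$\widehat ug$ specializes to $g$, and it is again generic over $\Bbbk$. We use
it to embed $K$ in $\cK$.

Let $\sB_0$ be the block diagonal matrix with blocks
$\left(\begin{smallmatrix}1&0\\ \mu_p+\mu_p^{-1}&1\end{smallmatrix}\right)$,
followed by a block $(1)$ if $m$ is odd. Modulo $\eps$ we have
$t^{-1}\sB\equiv\sB_0$ and $t^{-1}\sB^T\equiv\sB_0^T$. Hence
$\Sigma\equiv\sB_0^{-1}\sB_0^T$, whose $p$-th block has eigenvalues
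$-\mu_p^{\pm2}$. By Hensel's lemma, $\Sigma$ has eigenvalues
$\lambda_p\equiv-\mu_p^2$ in $\Omega'((\eps))$, and
$\iota\lambda_p=\lambda_p^{-1}$. We take these as the generators of the field
$E$ of Section \ref{sec3}. Then $E_0\subset\cK$ and
$\cK E=\Omega'((\eps))$, so all norms have even valuation. Let $K_1:=KE_0$ and
$F_1:=FE_0$ inside $\cK$. As $E_0$ is algebraic over $\Bbbk(\chi)$, the
bracket extends to $K_1$ with $F_1$ central. By Lemma \ref{lem2.2}, the
assumptions of Section \ref{sec3} hold for $K_1\supseteq F_1$.

The valuation $\nu$ is trivial on $F_0$, with residues in $\Omega$. The
residues of the $\lambda_p$ are algebraically independent over $\Omega$. By
\eqref{E4.1.1}, $\nu$ is trivial on $F_1$.

The projections onto the spaces $V_i$ are integral, and modulo $\eps$ they are
the projections onto the blocks of $\sB_0$. Let $e$ be the projection to $V_1$
of the first basis vector. The first row and column of $\sB$ are divisible by
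$\eps$, so $\sB(e,e)\equiv\eps$ modulo $\eps^2$. The third basis vector lies
in a different block, with index $j=0$ if $m=3$ and $j=2$ otherwise. Its
projection $e'$ to $V_j$ satisfies $\sB(e',e')\equiv1$ modulo $\eps$. Thus
$\nu(h_1h_j)$ is odd.

If $K$ had a polynomial flag over $F$, the same generators would work for
$K_1$ over $F_1$. By Corollary \ref{cor3.2}, $h_1h_j$ would be a norm times an
element of $F_1^\times$, and $\nu(h_1h_j)$ would be even. This is a
contradiction.
\end{proof}

\section{Untwisted pairs}\label{sec5}

We build $G$ birationally from three double Bruhat cells and an affine space.
Let $\fq_s$ and $\fq_s'$ have empty triples, and the Cartan parts of $\fq$ and
$\fq'$ respectively. For a subset $I_0\subseteq I_1$, set
\begin{gather*}
U:=U^+_{I_0}\cap L_{I_1},\qquad M:=\{\widehat u\mid u\in U\},\qquad
Z:=B^+w_{I_0}B^+\cap B^-,\\
C:=\{s\in G\mid sB^+=nw_{I_0}B^+\text{ and }sB^-=\gamma_+(n)B^-
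\text{ for some }n\in N^+\}.
\end{gather*}
Note that $C\subseteq P^+_{I_1}\cap P^-_{I_2}$ and $CH=C$.

\begin{lemma}\label{lem5.1}
\begin{enumerate}
\item $M$ is a subgroup, and the left $M$-invariant rational functions on any
$G_{\fq,\fq''}$ are closed under the bracket.
\item $C\subseteq N^+B^-$, and the projection to $B^-$ makes $C$ a trivial
$M$-torsor over $Z$.
\item The bracket of $G_{\fq,\fq_s}$ induces a bracket on $M\backslash C$.
With this bracket, $M\backslash C$ is isomorphic to the Poisson subvariety $Z$
of $G_{\fq_s,\fq_s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The subgroup $\gamma_+(U)$ is normal in $N^+_{I_2}$, and $M$ is the set of
$n\in N^+_{I_2}$ with $n\equiv\gamma_+(n)$ modulo $\gamma_+(U)$. So $M$ is a
subgroup. Its Lie algebra, placed in $\fg_\Delta$, is congruent modulo $\fq$
to $0\oplus\gamma\fu$. Its annihilator in $\fq$ is therefore the subalgebra
$$\fq_0:=\{(a_1,a_2)\in\fq\mid a_1\in\fp^+_{I_0}\}.$$
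Now apply Lemma \ref{lem1.1}(4).

(2) Each $b\in Z$ lies in $n_bw_{I_0}B^+$ for a unique $n_b\in N^+_{I_0}$,
which depends regularly on $b$. An element $s$ belongs to $C$ if and only if
$s=\gamma_+(n)b$, where $b\in Z$ and $u:=\gamma_+(n)^{-1}n$ lies in
$n_bU^+_{I_0}$. Here $\gamma_+(n)=\widehat u$, which depends only on the
projection of $u$ to $N^+_{I_1}$. So
$C=\{\widehat u\,b\mid b\in Z,\ u\in n_bU\}$. By the description of $M$ in
(1), the elements $\widehat u$ with $u\in n_bU$ form the coset
$M\widehat{n_b}$.

(3) The variety $C$ is the preimage, under the smooth map
$G\to G/B^+\times G/B^-$, of the orbit of $(w_{I_0}B^+,B^-)$ under the group
of pairs $(n,\gamma_+n)$. The algebra $\fq_0$ is the sum of the Lie algebra of
this group and a subspace which fixes that point. So $\fq_0$ is tangent to the
orbit. Since $\fq_s\subseteq\fb^+\oplus\fb^-$, Lemma \ref{lem1.1}(1) shows
that the Hamiltonian vector fields of $M$-invariant functions are tangent to
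$C$. Hence the restriction to $C$ of the bracket of two such functions depends
only on their restrictions.

By (2), we may compute this bracket with left $N^+$-invariant functions. Their
gradients $\nabla\phi$ lie in $\fb^+$. The $r$-matrices of $\fq$ and $\fq_s$
agree on $\fh$, and both preserve $\fn^+$. So \eqref{E1.0.1} gives the same
result for $G_{\fq,\fq_s}$ as for $G_{\fq_s,\fq_s}$. The result is left
$N^+$-invariant by Lemma \ref{lem1.1}(4), so it can be evaluated on $Z$.
\end{proof}

Now assume that the pair is periodic and untwisted. Choose one component $J$
in each $\theta$-orbit of components of $I_1$, and call it \emph{marked}. For
marked $J$, write $\fs_J=\sll(V_J)$ with $\dim V_J=m_J$. Let $v_J\in V_J$ be a
highest weight vector. Obtain $I_0$ from $I_1$ by removing from each marked
$J$ the end root which corresponds to the line $\Bbbk v_J$. Then
$$U=\prod_JU_J,\qquad U_J=\{1+v_J\otimes\xi\mid\xi\in V_J^*,\ \xi(v_J)=0\}.$$
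Define $M$, $C$, $Z$ as above. Define $C'$, $Z'$ in the same way from $\fq'$
and the subset $I_0':=I_1'$, for which the group $M'$ is trivial. Finally, let
$$Y:=B^+w_{I_1}w_0B^+\cap B^-w_{I_2}w_0B^-\ \subseteq\ G_{\fq_s,\fq_s'} .$$
The torus $H\times H$ acts freely on $C\times Y\times C'$ by
$(s,y,s')\mapsto(sh,h^{-1}yh',s'h')$.

\begin{proposition}\label{pro5.2}
The map $(s,y,s')\mapsto g:=sys'^{-1}$ induces a birational morphism
$$(C\times Y\times C')/(H\times H)\longrightarrow G^\circ .$$
At each point of the image, $v_J$ is a cyclic vector for $A_J\in PGL(V_J)$.
\end{proposition}

\begin{proof}
Clearly $g\in G^\circ$. Put $d:=|w_{I_1}|$. Then
$\dim C=\dim C'=d+\dim H$ and $\dim Y=\dim G-2d$. The source is thus
irreducible of dimension $\dim G$, and it suffices to prove injectivity.

The Borel subalgebras $\Ad_s\fb^+\subseteq\fp^+_{I_1}$ and
$\Ad_s\fb^-\subseteq\fp^-_{I_2}$ correspond to Borel subalgebras
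$\ff_1\subset\fs_{I_1}$ and $\ff_2\subset\fs_{I_2}$. These determine the coset
$sH$. In the same way $s'$ gives $\ff_1'$ and $\ff_2'$. We show that $g$
determines all four.

The definition of $C'$ gives $\gamma'\ff_1'=\ff_2'$. The element
$w_{I_i}w_0$ maps $I_i'$ onto $I_i$, so the condition $y\in Y$ gives
$\Ad(l_iw_0)\ff_i'=\ff_i$ for $i=1,2$. Therefore
$$A\ff=\ff_1,\qquad\text{where}\quad\ff:=\gamma^{-1}\ff_2 .$$
By the definition of $C$, the subalgebras $\ff$ and $\ff_1$ are induced by
$\Ad_n\fb^-$ and $\Ad_{nw_{I_0}}\fb^+$ for some $n\in N^+$. So they agree on
the unmarked components. On a marked component $J$, if $\ff$ is the stabilizer
of the flag $0=\mathcal F_0\subset\dots\subset\mathcal F_{m_J}=V_J$, then
$\ff_1$ is the stabilizer of the flag $(\Bbbk v_J+\mathcal F_{i-1})_i$. Going
once around the $\theta$-orbit of $J$, we get
$$A_J\mathcal F_i=\Bbbk v_J+\mathcal F_{i-1}\qquad(1\le i\le m_J).$$
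Hence $\mathcal F_i$ is spanned by $A_J^{-1}v_J,\dots,A_J^{-i}v_J$, and $v_J$
is cyclic. So $g$ determines $\ff$ on the marked components, and then on all
components by applying powers of $A$. The relations above now determine
$\ff_1$, $\ff_2$, $\ff_1'$ and $\ff_2'$.
\end{proof}

\begin{theorem}[Gel'fand--Kirillov Problem]\label{thm5.3}
If $(\fq,\fq')$ is untwisted, then $K:=K\{\fq,\fq'\}$ is skew.
\end{theorem}

\begin{proof}
By Corollary \ref{cor1.3} we may assume that the pair is periodic. Let
$K^M\subseteq K$ be the Poisson subfield of left $M$-invariants. By
Proposition \ref{pro5.2} and Lemmas \ref{lem5.1} and \ref{lem1.1}(2)(3),
$$K^M\cong\Bbbk(Z\times Y\times Z')^{H\times H}$$
as Poisson fields, where $Z'$ carries the negative of its bracket. Each of
$Z$, $Y$, $Z'$ contains an open torus as in Lemma \ref{lem7.3}. Let $\TT$ be
the quotient of the product of these tori by the subtorus $H\times H$. Then
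$K^M=\Bbbk(\TT)$, and the characters of $\TT$ are log-canonical. Choose a
section of the quotient map. By Lemma \ref{lem5.1}(2), we obtain a birational
morphism
$$U\times\TT\to G^\circ,\qquad(u,t)\mapsto\widehat u\,g(t).$$

Let $J$ be marked and $m:=m_J$. Since $\TT$ has trivial Picard group,
$A_J(g(t))$ lifts to a morphism $\tilde A_J\colon\TT\to GL(V_J)$. Its
determinant $\Delta_J$ is a unit on $\TT$, so it is a scalar multiple of a
character. Define functions $c_{J,i}$ on $U\times\TT$ by
$$\det\bigl(z-\tilde A_J(t)u_J^{-1}\bigr)
=z^m+c_{J,1}z^{m-1}+\dots+c_{J,m-1}z+(-1)^m\Delta_J .$$
If $u_J=1+v_J\otimes\xi$, the left side equals
$$\det(z-\tilde A_J)+\xi\bigl(\operatorname{adj}(z-\tilde A_J)\,\tilde A_Jv_J\bigr).$$
As $v_J$ is cyclic, the second term is an injective linear function of $\xi$.
So the $c_{J,i}$ are affine coordinates on $U_J$ for each $t$. Therefore a
basis of the characters of $\TT$, together with all the $c_{J,i}$, freely
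generates $K$.

By Lemma \ref{lem2.1}(3), $A_J(\widehat u\,g(t))$ is conjugate to the class of
$\tilde A_J(t)u_J^{-1}$ in $PGL(V_J)$. Hence $c_{J,i}^m/\Delta_J^i$ is an
invariant function of $A$, and it is central by Lemma \ref{lem2.3}(1). That
is,
$$c_{J,i}^{-1}\{c_{J,i},-\}=\tfrac im\,\Delta_J^{-1}\{\Delta_J,-\}.$$
Since $\Delta_J$ is a scalar multiple of a character, each $c_{J,i}$ is
log-canonical with all characters of $\TT$. Using the formula once more, the
$c_{J,i}$ are log-canonical with one another.
\end{proof}

Theorem \ref{thm0.6} follows from Lemma \ref{lem7.1} and Theorems
\ref{thm4.1} and \ref{thm5.3}.

\section{Poisson--Lie groups and the cluster problem}\label{sec6}

We write $i$ for the simple root $\alpha_i$, in Bourbaki's numbering.

\begin{examples}\label{exa6.1}
\textbf{(1)} \emph{For $SL_n$ with $n\ge8$, let $\gamma=\gamma'$ be the
triple}
$$1\mapsto n-3,\qquad2\mapsto n-2,\qquad n-2\mapsto3,\qquad n-1\mapsto2 .$$
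\emph{This pair is twisted.} The map is an isometry because $3$ and $n-3$ are
not adjacent. Its strings are $n-1\mapsto2\mapsto n-2\mapsto3$ and
$1\mapsto n-3$, so it is a triple. Since $i^*=n-i$, we find that $I_\infty=I_1$
and that $\theta$ interchanges $1$ and $2$.

\textbf{(2)} \emph{In type $D_n$ with $n\ge5$ odd, let $\gamma=\gamma'$ be the
triple}
$$n-1\mapsto1,\qquad n-2\mapsto2,\qquad n\mapsto3 .$$
\emph{This pair is twisted.} The involution $*$ interchanges $n-1$ and $n$,
and fixes the other roots. So $\theta$ reverses the component
$\{n-1,n-2,n\}$.

\textbf{(3)} \emph{If the two triples may differ, there is a twisted pair for
$SL_5$.} Take $\gamma\colon1\mapsto3,\ 2\mapsto4$ and
$\gamma'\colon3\mapsto2,\ 4\mapsto1$. Then $\theta$ interchanges $1$ and $2$.
\end{examples}

\begin{proof}[Proof of Corollary \ref{cor0.7}]
(1) Apply Theorem \ref{thm0.6} to Examples \ref{exa6.1}(1)(2). If the
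coordinate ring of $G$ is an upper cluster algebra, ordinary or generalized,
then any extended cluster freely generates $\Bbbk(G)$. So a compatible cluster
structure would make $K\{\fq,\fq\}$ skew.

(2) We show that $(\fq,\fq)$ is untwisted. If $*$ is trivial, then $\theta$ is
the identity. It remains to consider the types $A_2,\dots,A_6$ and $E_6$.
Since $\gamma=\gamma'$, we have $\theta^{-1}=*\theta*$. Hence $I_\infty$ is
stable under $*$, and then so is $\gamma I_\infty$. Let $I$ be the union of
the components of $I_\infty$ with more than one root. If $I\ne\emptyset$, then
$I$ and $\gamma I$ are distinct, isometric, $*$-stable proper subdiagrams
without isolated vertices. The nonempty proper subdiagrams which are
$*$-stable and have no isolated vertices are as follows, each type occurring
once:
$$\begin{array}{c|c|c|c|c}
A_2,\ A_3&A_4&A_5&A_6&E_6\\ \hline
\text{none}&A_2&A_3,\ 2A_2&A_2,\ A_4,\ 2A_2&A_2,\ A_3,\ D_4,\ 2A_2,\ A_5
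\end{array}$$
So $I=\emptyset$, and the pair is untwisted.
\end{proof}

We end with some questions left open by these results.

\begin{questions}\label{que6.2}
\begin{enumerate}
\item Does the generalized form of Conjecture \ref{con0.4} hold for all
untwisted triples, when $G$ is simply connected?
\item For two twisted pairs, when are the Poisson fields isomorphic? Do they
determine the sizes of the reversed components?
\item Does the criterion of Theorem \ref{thm0.6} also decide when the division
ring of the corresponding nonstandard quantum group is that of a quantum
torus?
\end{enumerate}
\end{questions}

\section{Appendix: Three standard facts}\label{sec7}

\begin{lemma}\label{lem7.1}
A skew Poisson field has a polynomial flag over its center.
\end{lemma}

\begin{proof}
Let $\{x_i,x_j\}=q_{ij}x_ix_j$. The derivations
$x_i^{-1}\{x_i,-\}=\sum_jq_{ij}x_j\partial_j$ are vector fields of the torus
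action. A rational function killed by all of them is invariant under the
smallest subtorus whose Lie algebra contains them. So the center is generated
by the monomials $x^a$ with $\sum_jq_{ij}a_j=0$ for all $i$. These exponents
form a direct summand of $\ZZ^n$. The monomials given by a basis of a
complement are log-canonical, and they freely generate the field over its
center.
\end{proof}

Let $O$ be a discrete valuation ring of $K$, and let $w$ be a real-valued
function on $K^m\setminus\{0\}$. A basis $(f_j)$ \emph{splits} $w$ if
$w(\sum c_jf_j)=\min(\nu(c_j)+w(f_j))$ for all coefficients $c_j$.

\begin{lemma}\label{lem7.2}
If some basis of $K^m$ splits $w$, then some $O$-basis of $O^m$ splits $w$.
\end{lemma}

\begin{proof}
Let $(f_j)$ split $w$, and write an $O$-basis as $b_i=\sum_jc_{ij}f_j$. Choose
$(i,j)$ for which $\nu(c_{ij})+w(f_j)$ is least. Replacing $f_j$ by $b_i$ gives
another basis which splits $w$. Subtracting $O$-multiples of $b_i$ from the
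other $b_{i'}$ puts them in the span of the remaining $f_{j'}$. Now use
induction on $m$.
\end{proof}

\begin{lemma}\label{lem7.3}
Let $\fq$ and $\fq'$ have empty triples, and let $w,w'$ be Weyl group
elements. The double Bruhat cell $B^+wB^+\cap B^-w'B^-$ is an irreducible
Poisson subvariety of $G_{\fq,\fq'}$ of dimension $|w|+|w'|+\dim H$. It
contains an open torus whose characters are log-canonical, and on which left
and right multiplication by $H$ act by translations.
\end{lemma}

\begin{proof}
For simply connected $G$, the torus is the factorization chart of Fomin and
Zelevinsky \cite[Theorem 1.2]{FZ}. Its coordinates are log-canonical for the
standard bracket \cite{KZ}. Changing the Cartan parts adds a constant bivector
built from the action of $H\times H$, which preserves this property. For other
$G$, divide by a finite central subgroup.
\end{proof}

\begin{thebibliography}{CTKPR}

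\bibitem[ABM]{ABM} A. Alekseev, H. Bursztyn and E. Meinrenken,
\emph{Pure spinors on Lie groups}, Ast\'erisque \textbf{327} (2009), 131--199.

\bibitem[AM]{AM} M. Artin and D. Mumford,
\emph{Some elementary examples of unirational varieties which are not
rational}, Proc. London Math. Soc. (3) \textbf{25} (1972), 75--95.

\bibitem[BD]{BD} A. A. Belavin and V. G. Drinfeld,
\emph{Triangle equations and simple Lie algebras}, Soviet Sci. Rev. Sect. C
\textbf{4} (1984), 93--165.

\bibitem[CTKPR]{CTKPR} J.-L. Colliot-Th\'el\`ene, B. Kunyavski\u\i,
V. L. Popov and Z. Reichstein,
\emph{Is the function field of a reductive Lie algebra purely transcendental
over the field of invariants for the adjoint action?}, Compos. Math.
\textbf{147} (2011), 428--466.

\bibitem[Ei]{Ei} I. Eisner,
\emph{Exotic cluster structures on $SL_5$}, J. Phys. A \textbf{47} (2014),
474002.

\bibitem[FZ]{FZ} S. Fomin and A. Zelevinsky,
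\emph{Double Bruhat cells and total positivity}, J. Amer. Math. Soc.
\textbf{12} (1999), 335--380.

\bibitem[GSV1]{GSV1} M. Gekhtman, M. Shapiro and A. Vainshtein,
\emph{Cluster structures on simple complex Lie groups and Belavin--Drinfeld
classification}, Mosc. Math. J. \textbf{12} (2012), 293--312.

\bibitem[GSV2]{GSV2} \bysame,
\emph{A plethora of cluster structures on $GL_n$}, Mem. Amer. Math. Soc.
\textbf{297} (2024).

\bibitem[GSV3]{GSV3} \bysame,
\emph{Periodic staircase matrices and generalized cluster structures}, Int.
Math. Res. Not. (2022), 4181--4221.

\bibitem[GSV4]{GSV4} \bysame,
\emph{A unified approach to exotic cluster structures on simple Lie groups},
arXiv:2308.16701.

\bibitem[GK]{GK} I. M. Gel'fand and A. A. Kirillov,
\emph{Sur les corps li\'es aux alg\`ebres enveloppantes des alg\`ebres de
Lie}, Publ. Math. IH\'ES \textbf{31} (1966), 5--19.

\bibitem[GL]{GL} K. R. Goodearl and S. Launois,
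\emph{The Dixmier--Moeglin equivalence and a Gel'fand--Kirillov problem for
Poisson polynomial algebras}, Bull. Soc. Math. France \textbf{139} (2011),
1--39.

\bibitem[GZ]{GZ} K. R. Goodearl and J. J. Zhang,
\emph{Poisson fields of two variables}, arXiv:2605.24835.

\bibitem[HTWZ]{HTWZ} H. Huang, X. Tang, X. Wang and J. J. Zhang,
\emph{Poisson valuations}, arXiv:2309.05511.

\bibitem[KZ]{KZ} M. Kogan and A. Zelevinsky,
\emph{On symplectic leaves and integrable systems in standard complex
semisimple Poisson--Lie groups}, Int. Math. Res. Not. (2002), 1685--1702.

\bibitem[LV]{LV} Z. Liu and D. Voloshyn,
\emph{Belavin--Drinfeld bivectors and Poisson deformations},
arXiv:2611.21263.

\bibitem[LY]{LY} J.-H. Lu and M. Yakimov,
\emph{Group orbits and regular partitions of Poisson manifolds}, Comm. Math.
Phys. \textbf{283} (2008), 729--748.

\bibitem[Pr]{Pr} A. Premet,
\emph{Modular Lie algebras and the Gelfand--Kirillov conjecture}, Invent.
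Math. \textbf{181} (2010), 395--420.

\bibitem[STS]{STS} M. A. Semenov-Tian-Shansky,
\emph{Dressing transformations and Poisson group actions}, Publ. Res. Inst.
Math. Sci. \textbf{21} (1985), 1237--1260.

\bibitem[Ya]{Ya} M. Yakimov,
\emph{Symplectic leaves of complex reductive Poisson--Lie groups}, Duke Math.
J. \textbf{112} (2002), 453--509.

\end{thebibliography}

\end{document}
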